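\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\title{Indices of terminal singularities and termination of flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\D}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\down}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\up}[1]{\left\lceil #1\right\rceil}
\newcommand{\fr}[1]{\langle #1\rangle}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
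\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{say}[subsection]{}
\newtheorem{rem}[subsection]{Remark}

\begin{document}

\begin{abstract}
We prove that Shokurov's index conjecture implies termination of
flips for projective klt pairs with rational boundary in all
dimensions. Only terminal singularities whose minimal log
discrepancy is an integer are needed. Termination also follows if,
in each dimension, the minimal log discrepancies of terminal
singularities are nowhere dense. The proofs use twisted products of
singularities, which allow one to round, select and cancel
discrepancies.
\end{abstract}
\maketitle

\section{Introduction}

Singularities over which only few divisors can have small
discrepancy are expected to be bounded. Shokurov's exceptional
singularities are the basic instance. For example, Ishii and
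Prokhorov \cite{IP} showed that, in each dimension, exceptional
canonical singularities defined by non-degenerate weighted
homogeneous polynomials have only finitely many weights. This paper
concerns the form of this principle which governs termination of
flips.

Shokurov \cite{Sh} deduced termination from two conjectures on
minimal log discrepancies (mld's): lower semicontinuity and the
ascending chain condition (ACC). The former was recently proved by
Landi \cite{La}, while the latter is open. Han and Liu \cite{HL}
showed that it is enough to know the ACC for terminal pairs and for
exceptionally non-canonical pairs. Termination itself is known for
klt pairs with big boundary (\cite{Ha}, see also \cite{HQZ}) and in
dimension four (\cite{AHK}, \cite{OA}). We replace the ACC by either
of two statements which involve only terminal singularities without
boundary, and only integers:
\begin{enumerate}
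\item[(I)]
for all positive integers $N$, $k$, the indices of $N$-dimensional
terminal singularities with mld equal to $k$ are bounded;
\item[(G)]
for all positive integers $N$, $k$, there is $\delta>0$ such that no
$N$-dimensional terminal singularity has mld in $(k-\delta,k)$.
\end{enumerate}
Statement (I) is a special case of Shokurov's index conjecture,
which predicts that the index is bounded in terms of the dimension
and the mld. That conjecture holds for canonical threefolds
\cite{Ka} and for quotient singularities \cite{NS1}, and it fails
for non-klt singularities \cite{NS2}. Unlike the ACC, it concerns
one value of the mld at a time. Statement (G) is a special case of
the ACC, and we shall see that it is equivalent to the nowhere
density of the mld's of terminal singularities in every dimension.

Our main result, Theorem~\ref{main}, is that \emph{each of
\textup{(I)} and \textup{(G)} implies that every sequence of flips
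of projective klt pairs with rational boundary terminates}. We prove
neither (I) nor (G), so termination itself is not settled here. What
we prove unconditionally is that one infinite sequence of flips
produces counterexamples to both statements, in a higher dimension.

In \S 3, we construct from a singularity new ones whose
discrepancies are prescribed piecewise linear functions of the old
discrepancies. These are diagonal quotients of products. Such
quotients are used in \cite{ETW} to construct Calabi--Yau varieties
of large index, and sums of fractional parts play the same role for
toric singularities in \cite{Bo}.
In \S 4, we apply the construction to singularities with boundedly
many discrepancies below a fixed rational number. We also show that
(I) implies the gap conjecture for non-canonical singularities, and
that under the index conjecture for klt singularities no strictly
increasing sequence of mld's has a rational limit.
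In \S 5, we refine Shokurov's argument to find such singularities on
an infinite sequence of flips.

\section{Preliminaries}

We work over $\bC$ and follow the terminology of \cite{KM}. In a
pair $(X,\D)$ the boundary $\D$ is an effective $\bQ$-divisor, and
$a(E,X,\D)$ denotes the \emph{log} discrepancy of a prime divisor
$E$ over $X$. The pair is \textsl{$\ep$-lc} if $a(E,X,\D)\ge\ep$ for
all $E$, exceptional or not. A \textsl{singularity} $(X,x)$ is a germ
at a closed point, with no boundary. Its \textsl{index} is the least
$r>0$ such that $rK_X$ is Cartier at $x$.

For $t\in\bR$, let $\fr{t}$ be the number in $(0,1]$ congruent to $t$
modulo $\bZ$. Thus $\fr{0}=1$, and
\begin{equation}\label{floor}
t+\fr{-t}=\down{t}+1 .
\end{equation}

\begin{say}\label{forms}
By a \textsl{valuation} of a function field we mean $v=k\ord_E$,
where $E$ is a prime divisor on a normal model and $k$ is a positive
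integer. The restriction of a valuation to a subfield containing
$\bC$ is a valuation or is trivial. We put
$A_{X,\D}(v)=k\,a(E,X,\D)$. For a non-zero rational $m$-canonical
form $\eta$ we put
\[
A_\eta(v)=k\Bigl(1+\frac1m\ord_E\eta\Bigr).
\]
The same formulas are used for rational $k>0$, and both functions
are $0$ on the trivial valuation. If $\eta$ generates
$\OOO_X(m(K_X+\D))$ at the center of $v$, then
$A_\eta(v)=A_{X,\D}(v)$. If $\eta$ is a form on a field $K$ and $w$
is a valuation of a finite extension of $K$, then
$A_\eta(w)=A_\eta(w|_K)$ by the ramification formula.
\end{say}

\begin{defn}
Let $(X,\D)$ be klt and let $\xi$ be a point of the scheme $X$ other
than the generic one. Put
\[
\La(\xi)=\{A_{X,\D}(v)\mid v \text{ is a valuation with center }\xi\},
\qquad \mld(\xi)=\min\La(\xi).
\]
\end{defn}

\begin{lem}\label{product}
Let $\eta_l$ be a rational $m$-canonical form on a variety $X_l$ for
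$l=1,\dots,p$, and let $\eta$ be the exterior product of these
forms. If $w$ is a valuation on $X_1\times\dots\times X_p$ with
restrictions $w_l$ to the factors, then
\[
A_\eta(w)-\sum A_{\eta_l}(w_l)\in\bZ_{\ge0}.
\]
Any $w_1,\dots,w_p$, not all trivial, are the restrictions of a
valuation $w$ for which this difference is $0$.
\end{lem}

\begin{proof}
Choose smooth affine models $Y_l$ as follows. If $w_l$ is trivial,
then $\dv\eta_l=0$ on $Y_l$. Otherwise $w_l=k_l\ord_{E_l}$ for a
smooth divisor $E_l\subset Y_l$ which supports $\dv\eta_l$. The
valuation $w$ has a center on $Y=\prod Y_l$. The difference in
question equals $A_{Y,E}(w)$, where $E$ is the sum of the pull-backs
of the $E_l$. This is a non-negative integer, since $E$ is a reduced
simple normal crossing divisor. It vanishes for the monomial
valuation with weights $k_l$ along these pull-backs.
\end{proof}

We call the last valuation the \textsl{product} of the $w_l$.

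\begin{cor}\label{additive}
A product of klt singularities is klt. Its mld is the sum of the
mld's of the factors, and its index is divisible by the index of each
factor. A product of terminal singularities is terminal.
\end{cor}

\begin{proof}
The klt property and the formula for the mld follow from
Lemma~\ref{product}. For the index, restrict to the product of one
factor with a general point of the others. Let the factors be
terminal and let $w$ have log discrepancy at most $1$. Then each
$w_l$ is trivial or is the order along a divisor on $X_l$. So the
center of $w$ meets the smooth locus, and $w$ is not exceptional.
\end{proof}

The next lemma is standard (cf. \cite{Am}).

\begin{lem}\label{resolution}
Let $(X,\D)$ be klt.
\begin{enumerate}
\item[(i)]
Let $F\subsetneq X$ be closed, and assume that $a(E,X,\D)\ge\mu$ for
every $E$ with center in $F$. Then only finitely many such $E$
satisfy $a(E,X,\D)<\mu+1$.
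\item[(ii)]
Let $F$ be the closure of $\xi$, and put $e=\dim F$. For a general
closed point $x\in F$ we have $\mld(x)=\mld(\xi)+e$ and
$\La(x)\subset\La(\xi)+e+\bZ_{\ge0}$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a log resolution $Y\to X$ and a reduced simple normal crossing
divisor $D=\sum D_j$ on $Y$ which contains the exceptional locus and
the proper transform of $\D$, such that the preimage of $F$ is a
union of some of the $D_j$. Let $w$ be a valuation with center in
$F$, let $C$ be its center on $Y$, and let $S$ be the smallest
stratum of $D$ containing $C$. Let $v$ be the monomial valuation
along $S$ with weights $w(D_j)$. Then $v$ has center in $F$, and
\[
A_{X,\D}(w)=A_{X,\D}(v)+A_{Y,D}(w).
\]
The last term is an integer, not less than the codimension of $C$ in
$S$, and it vanishes only if $w=v$.

In (i) it follows that $\ord_E$ is monomial. Its weights are bounded
because all $a(D_j,X,\D)$ are positive.

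In (ii) choose a smooth point $x$ of $F$ such that every stratum over
$F$ which meets the fiber over $x$ dominates $F$ and is smooth over a
neighborhood of $x$ in $F$. If $w$ has center $x$, then $v$ has
center $\xi$, and $C$ has codimension at least $e$ in $S$. This
proves the inclusion. The displayed formula also shows that
$\mld(\xi)$ is attained by some $D_j$. Blowing up a component of the
fiber of this $D_j$ over $x$ gives a divisor with log discrepancy
$\mld(\xi)+e$.
\end{proof}

\begin{thm}[{\cite[Theorem 1.1 and Corollary 1.4]{La}}]\label{landi}
For a klt pair $(X,\D)$, the function $x\mapsto\mld(x)$ on the closed
points of $X$ is lower semicontinuous and is at most $\dim X$.
\end{thm}

\section{Twisted products of singularities}

\begin{say}\label{setup}
Let $(X,x)$ be a klt singularity of index $r$, and let $\omega$ be a
non-zero rational form of top degree on $X$. After shrinking $X$, we
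have $r\dv\omega=\dv f$ for a rational function $f$. The index one
cover $\widetilde X\to X$ is obtained by adjoining $u=f^{1/r}$. It is
\'etale over the smooth locus of $X$ and has one point $\tilde x$
over $x$. The form $\omega/u$ generates its canonical sheaf. For a
valuation $v$ with a center on $X$,
\begin{equation}\label{phase}
A_X(v)=A_\omega(v)-v(f)/r\equiv -v(f)/r \pmod{\bZ}.
\end{equation}

Let $U$ be the $\bQ$-Gorenstein affine toric variety given by a
lattice $\mathsf N$ and a full-dimensional cone
$\sigma\subset\mathsf N_\bR$ with interior $\sigma^0$. Let $o\in U$
be the fixed point, and let $\ell$ be the linear form equal to $1$ on
the primitive generators of $\sigma$. We write $y^m$ for the monomial
given by an element $m$ of the dual lattice. Fix
$\lambda\in\mathsf N$ and an integer $p\ge1$. Let $\zeta\in\mu_r$ act
on $\widetilde X^p\times U$ by
\[
u_l\mapsto\zeta u_l\quad(l=1,\dots,p),\qquad
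y^m\mapsto\zeta^{-m(\lambda)}y^m ,
\]
where the subscript $l$ denotes pull-back from the $l$-th factor. The
\textsl{twisted product} is the quotient
\[
Y=(\widetilde X^p\times U)/\mu_r ,
\]
considered at the image $y_0$ of $(\tilde x,\dots,\tilde x,o)$. We
attach to it the function
\[
\varphi(t)=pt+\min\{\ell(n)\mid n\in(\mathsf N+t\lambda)\cap\sigma^0\},
\qquad t\in\bQ .
\]
In the main case, $U=\bC^s$ with $s\ge0$ and
$\lambda=(d_1,\dots,d_s)\in\bZ^s$. Then
\begin{equation}\label{phi}
\varphi(t)=pt+\fr{d_1t}+\dots+\fr{d_st}.
\end{equation}
For an expression $\varphi$ of this form we denote $(Y,y_0)$ by
$X[\varphi]$. Its dimension $p\dim X+s$ does not depend on the
integers $d_j$.
\end{say}

\begin{prop}\label{twist}
In the situation of \ref{setup}, the singularity $(Y,y_0)$ is klt and
\[
\mld(y_0)=\min_{t\in\La(x)}\varphi(t).
\]
If $U=\bC^s$, then moreover the following hold.
\begin{enumerate}
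\item[(i)]
$\La(y_0)\subset\varphi(\La(x))+\bZ_{\ge0}$.
\item[(ii)]
The index of $(Y,y_0)$ is $r/\gcd(r,\,p+\sum d_j)$.
\item[(iii)]
If $X$ is terminal, then so is $Y$.
\item[(iv)]
If $X$ is $\ep$-lc and $p\ep\ge1$, then $Y$ is canonical.
\end{enumerate}
\end{prop}

\begin{proof}
The action is free in codimension one, so $Y$ is klt. The functions
$z^m=u_1^{m(\lambda)}y^m$ are invariant. Regard them as the
characters of a torus $T$, and let $K_0$ be the function field of
$X^p\times T$. Then
\begin{equation}\label{field}
\bC(Y)=K_0(u_2/u_1,\dots,u_p/u_1).
\end{equation}
Let $\theta$ be an invariant volume form on $T$, and put
$\eta=\omega_1\wedge\dots\wedge\omega_p\wedge\theta$. Since
$du_1\wedge\omega_1=0$, the form $\eta$ does not change if $\theta$
is replaced by the corresponding form on the torus of $U$. Hence a
sufficiently divisible power of
\[
\Omega=\frac{y^\ell}{u_1\cdots u_p}\,\eta
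\]
generates a pluricanonical sheaf of $\widetilde X^p\times U$, and
also of $Y$.

Let $w$ be a valuation with a center on $Y$, and let $v_1,\dots,v_p$
be its restrictions to the copies of $\bC(X)$. Extend $w$, with
rational values, to $\widetilde X^p\times U$, and define $n\in\sigma$
by $m(n)=w(y^m)$. Then
\[
A_Y(w)=A_\eta(w|_{K_0})+\ell(n)-\sum v_l(f)/r .
\]
The function $A_\theta$ takes values in $\bZ_{\ge0}$ and vanishes on
toric valuations. So Lemma~\ref{product} and \eqref{phase} give
\begin{equation}\label{sum}
A_Y(w)=\sum_{l=1}^pA_X(v_l)+\ell(n)+b,\qquad b\in\bZ_{\ge0},
\end{equation}
and $b=0$ if $w|_{K_0}$ is the product of the $v_l$ and a toric or
trivial valuation of $T$. The numbers $w(u_l/u_1)$ and $w(z^m)$ are
integers. By \eqref{phase} this means that
\begin{equation}\label{congruence}
A_X(v_1)\equiv\dots\equiv A_X(v_p)\pmod\bZ,\qquad
n\in\mathsf N+A_X(v_1)\lambda .
\end{equation}
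The center of $w$ is $y_0$ exactly when all $v_l$ have center $x$ and
$n\in\sigma^0$. In that case $t=\min_lA_X(v_l)$ lies in $\La(x)$, and
\eqref{sum} and \eqref{congruence} give $A_Y(w)\ge\varphi(t)$. If
$U=\bC^s$, the difference is an integer, which proves (i).

Conversely, let $v$ be a valuation with center $x$, put $t=A_X(v)$,
and take $n\in(\mathsf N+t\lambda)\cap\sigma^0$. By \eqref{phase} the
vector $n+(v(f)/r)\lambda$ lies in $\mathsf N$, so it defines a toric
or trivial valuation of $T$. Let $w_0$ be the product of this
valuation with $p$ copies of $v$. We have $(u_l/u_1)^r=f_l/f_1$ and
$w_0(f_l/f_1)=0$, so the extension \eqref{field} is unramified over
$w_0$. Therefore an extension $w$ of $w_0$ to $\bC(Y)$ has integral
values. Its center is $y_0$, and $A_Y(w)=pt+\ell(n)$ by \eqref{sum}.
This proves the formula for $\mld(y_0)$.

Now let $U=\bC^s$. Then $\Omega$ generates the canonical sheaf at the
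fixed point over $y_0$, and $\zeta$ multiplies it by
$\zeta^{-p-\sum d_j}$. This gives (ii).

Assume that $X$ is terminal and $A_Y(w)\le1$. By \eqref{sum}, each
$v_l$ is trivial or is the order along a divisor on $X$. So the
center of $w$ lies over the smooth locus of $X^p$. There
$\widetilde X^p\times\bC^s$ is smooth and the action is free. Hence
$Y$ is smooth at the center of $w$, and $w$ is not exceptional. This
gives (iii).

For (iv), suppose first that $A_X(v_1)\in\bZ$. Then $A_Y(w)$ is a
positive integer by \eqref{sum} and \eqref{congruence}. Otherwise no
$v_l$ is trivial, and $A_Y(w)\ge p\ep\ge1$.
\end{proof}

Next we remove the boundary, again at the cost of raising the
dimension.

\begin{lem}\label{boundary}
Let $(X,\D)$ be an $\ep$-lc pair of dimension $n$ with $\ep>0$, let
$d\ge4$ be an integer such that $d\D$ is integral, and let
$\xi\in X$. Then there are a $\min\{\ep,1/d\}$-lc variety $W$ of
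dimension $n+d-2$ and a point $\xi'\in W$ such that
\[
\mld(\xi')=\mld(\xi),\qquad
\La(\xi')\subset\La(\xi)+\tfrac1d\bZ_{\ge0}.
\]
\end{lem}

\begin{proof}
Let $v$ be a valuation which computes $\mld(\xi)$. Replace $X$ by a
small $\bQ$-factorialization \cite[Corollary 1.4.3]{BCHM}, and $\xi$
by the center of $v$. This preserves $\mld(\xi)$ and does not enlarge
$\La(\xi)$. After shrinking, $X$ is affine and a multiple of $K_X+\D$
is principal. Write $G=d\D=\sum g_jG_j$.

Let $\Sigma\subset P=\bP^{d-2}$ be a smooth hypersurface of degree
$d$. Then $dK_P+(d-1)\Sigma\sim0$. Hence there is a rational
pluricanonical form $\eta$ on $X\times P$ such that $A_\eta$ is the
log discrepancy function of the pair
\[
\bigl(X\times P,\ \D\times P+(1-\tfrac1d)X\times\Sigma\bigr).
\]
By Lemma~\ref{product} this pair is $\min\{\ep,1/d\}$-lc. Let $\nu_j$
be the monomial valuation with weights $1$ and $g_j$ along
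$G_j\times P$ and $X\times\Sigma$. Then
\[
A_\eta(\nu_j)=(1-g_j/d)+g_j/d=1 .
\]

Let $R=\OOO(P\setminus\Sigma)$ and $R_k=H^0(P,\OOO_P(k\Sigma))$.
Choose vector subspaces $V_k$ with $R_k=V_0\oplus\dots\oplus V_k$.
Put $W=\Spec\mathcal A$, where
\[
\mathcal A=\sum_{k\ge0}H^0(X,\OOO_X(-kG))\otimes R_k
=\bigoplus_{k\ge0}H^0(X,\OOO_X(-kG))\otimes V_k .
\]
This subring of $\OOO(X)\otimes R$ is a quotient of the Segre product
of two finitely generated graded rings, so it is finitely generated.
For $h_k\in\bC(X)\otimes V_k$ we have
\[
\nu_j\Bigl(\sum h_k\Bigr)=\min_k\bigl(\ord_{G_j}h_k-kg_j\bigr).
\]
Indeed, the initial term of a non-zero $h_k$ has a pole of order
exactly $k$ along $\Sigma$, so initial terms with different $k$
cannot cancel. Thus $\mathcal A$ is defined in $\OOO(X)\otimes R$ by
the inequalities $\nu_j\ge0$. In particular, $W$ is normal.

We determine the prime divisors on $W$. Over $X\setminus\Supp G$, the
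variety $W$ is the product with $P\setminus\Sigma$. No prime divisor
$Q\subset W$ maps into a subset of codimension at least two in $X$.
For otherwise take a rational function on the affine variety $W$
whose only pole is $Q$. Since $\mathcal A$ is a direct sum of
reflexive $\OOO(X)$-modules, this function would lie in $\mathcal A$,
which is absurd. Finally, the localization of $\mathcal A$ at the
generic point of $G_j$ is
$\{h\in\bC(X)\otimes R\mid\nu_j(h)\ge0\}$. In this ring a local
equation of $G_j$ generates the prime ideal $\{\nu_j>0\}$. So exactly
one prime divisor of $W$ dominates $G_j$, and its valuation is
$\nu_j$.

It follows that $A_\eta=1$ on every prime divisor of $W$. Therefore
$\eta$ generates a pluricanonical sheaf of $W$, and $A_W=A_\eta$. The
product of $v$ with the trivial valuation of $P$ is non-negative on
$\mathcal A$ and has log discrepancy $\mld(\xi)$. Let $\xi'$ be its
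center. A valuation with center $\xi'$ restricts to a valuation on
$X$ with center $\xi$. Log discrepancies of $(P,(1-\frac1d)\Sigma)$
lie in $\frac1d\bZ_{\ge0}$, so Lemma~\ref{product} gives the required
inclusion, and then the equality of the mld's.
\end{proof}

\begin{cor}\label{terminal}
Given $n$, $d\ge4$ and $\ep>0$, put $p=\up{1/\ep}$ and $N=p(n+d-2)$.
Let $(X,\D)$ be an $\ep$-lc pair of dimension $n$ with $d\D$
integral, and let $\xi\in X$. Then there are an $N$-dimensional
terminal singularity $(X',x')$ and an integer $0\le c\le2N$ such that
\[
\mld(x')=p\cdot\mld(\xi)+c,\qquad
\La(x')\subset p\La(\xi)+c+\tfrac1d\bZ_{\ge0}.
\]
\end{cor}

\begin{proof}
Take $W$ and $\xi'$ from Lemma~\ref{boundary}, and pass to a general
closed point of the closure of $\xi'$ by
Lemma~\ref{resolution}~(ii). Form $W[\varphi]$ with $\varphi(t)=pt$.
By Proposition~\ref{twist} it is canonical, so it has a crepant
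terminal model $X'$ \cite[Corollary 1.4.3]{BCHM}. Take a valuation
computing the mld of $W[\varphi]$, and let $x'$ be a general closed
point of its center on $X'$. The formulas follow from
Proposition~\ref{twist} and Lemma~\ref{resolution}~(ii). Here
$c=pe+e'$, where $e$ and $e'$ are the dimensions of the two centers.
\end{proof}

\section{Singularities with few small discrepancies}

\begin{defn}
Let $\tau$ be a positive rational number and $m$ a positive integer.
A point $\xi$ of a klt pair is \textsl{$(\tau,m)$-sparse} if the set
$\La(\xi)\cap(0,\tau)$ is non-empty and has at most $m$ elements.
\end{defn}

\begin{say}\label{level}
Let $(X,x)$ be a $(\tau,m)$-sparse singularity. Fix a positive
integer $q$ with $q\tau\in\bZ$, and put
\[
\Phi(t)=qt+\fr{-qt}=\down{qt}+1 .
\]
Then $\Phi(t)\le q\tau$ for $t<\tau$, and $\Phi(t)\ge q\tau+1$ for
$t\ge\tau$. Let $L$ be the subset of $\La(x)$ on which $\Phi$ attains
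its minimum. It contains $\mld(x)$ and has at most $m$ elements. No
two of them are congruent modulo $\bZ$.
\end{say}

\begin{prop}\label{index}
Given $n$, $\tau$ and $m$, there are $N$ and $k_0$ with the following
property. For every $(\tau,m)$-sparse terminal singularity $(X,x)$ of
dimension $n$ and index $r$, there is an $N$-dimensional terminal
singularity whose mld is an integer at most $k_0$ and whose index is
divisible by $r$.
\end{prop}

\begin{proof}
\textbf{Step 1.} We single out one element of $L$. For an integer $D$
put
\[
B_D(t)=3\fr{Dt}+\fr{-3Dt}=\down{3\fr{Dt}}+1\in\{1,2,3,4\}.
\]
Let $t\ne t'$ be in $L$. Since $t-t'\notin\bZ$, some multiple
$D(t-t')$ is at distance at least $1/3$ from $\bZ$. For this $D$ we
have $|\fr{Dt}-\fr{Dt'}|\ge1/3$, hence $B_D(t)\ne B_D(t')$. So, with
$M=m^2$, we can choose integers $D_1,\dots,D_M$ such that the
functions $B_{D_j}$ separate the points of $L$. Put
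\[
\Psi=4^M\Phi+\sum_{j=1}^M4^{j-1}B_{D_j}.
\]
This function has integral values. The sum over $j$ varies by less
than $4^M$ and determines each $B_{D_j}$. Therefore $\Psi$ attains
its minimum on $\La(x)$ at a single point $t_*$, which lies in $L$.
Moreover $\Psi(t_*)\le4^M(q\tau+2)$.

\textbf{Step 2.} We cancel the fractional part of $t_*$. The
expressions
\[
\varphi_+(t)=\Psi(t)+\fr{t},\qquad \varphi_-(t)=\Psi(t)+\fr{-t}
\]
are of the form \eqref{phi}, with $p$ and $s$ depending only on $q$
and $m$. By Proposition~\ref{twist} the singularities
$X[\varphi_\pm]$ are terminal. Since $0<\fr{\pm t}\le1$, both
functions attain their minimum on $\La(x)$ at $t_*$. So the two mld's
are $\Psi(t_*)+\fr{\pm t_*}$.

The sum $p+\sum d_j$ is $0$ for $\Phi$ and for each $B_D$, hence it
is $\pm1$ for $\varphi_\pm$. Thus both singularities have index $r$.
By Corollary~\ref{additive}, the product
$X[\varphi_+]\times X[\varphi_-]$ is terminal, its index is divisible
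by $r$, and its mld is the bounded integer
\[
2\Psi(t_*)+\fr{t_*}+\fr{-t_*}. \qedhere
\]
\end{proof}

For (G) we use the function $\psi(t)=\fr{3t}+2\fr{-t}$. It is
positive and has period $1$, and
\begin{equation}\label{psi}
\psi(t)=1+t\quad\text{for }-\tfrac13<t<0,\qquad
\psi(t)>2\quad\text{for }0\le t<\tfrac13 .
\end{equation}

\begin{prop}\label{gap}
Let $(X,x)$ be a $(\tau,m)$-sparse terminal singularity of dimension
$n$, and let $q$ be as in \ref{level}. Let $b\ge3$ be an integer such
that the denominator of $\mld(x)$ is greater than $b^m$. Then there
is a terminal singularity of dimension $qn+4$ with mld in
$(k-1/b,k)$, for some integer $k\le q\tau+1$.
\end{prop}

\begin{proof}
Among the points $(Dt)_{t\in L}\in(\bR/\bZ)^L$ with $D=0,\dots,b^m$,
two lie in the same half-open cube of side $1/b$. Taking their
difference, we get an integer $D$ with $0<|D|\le b^m$ such that
\[
Dt\equiv\delta_t\pmod\bZ,\qquad|\delta_t|<1/b\qquad(t\in L).
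\]
For $t=\mld(x)$ we have $\delta_t\ne0$, by the assumption on the
denominator. Changing the sign of $D$ if necessary, we may assume
that this $\delta_t$ is negative.

Put $\varphi(t)=\Phi(t)+\psi(Dt)$ and $k=\Phi(\mld(x))+1$. If
$t\in\La(x)\setminus L$, then $\varphi(t)>k$. By \eqref{psi} the same
holds if $t\in L$ and $\delta_t\ge0$. If $t\in L$ and $\delta_t<0$,
then $\varphi(t)=k+\delta_t$. By Proposition~\ref{twist},
$X[\varphi]$ is the required singularity.
\end{proof}

\begin{thm}\label{finite}
Assume \textup{(I)} or \textup{(G)}. Fix positive integers $n$, $d$,
$m$, a rational number $\tau>0$ and $\ep>0$. Let $(X,\D)$ run over
the $n$-dimensional $\ep$-lc pairs with $d\D$ integral, and let $\xi$
run over their $(\tau,m)$-sparse points. Then $\mld(\xi)$ takes only
finitely many values.
\end{thm}

\begin{proof}
Replacing $d$ by a multiple, we may assume that $d\ge4$. Apply
Corollary~\ref{terminal}. There are finitely many possibilities for
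$c$, and $(X',x')$ is $(p\tau+c,\,m\up{dp\tau})$-sparse. So it is
enough to treat terminal singularities $(X,x)$.

Under (I), Proposition~\ref{index} bounds the index of $(X,x)$, and
hence the denominator of $\mld(x)$. Under (G), Proposition~\ref{gap}
bounds this denominator directly. Since $0<\mld(x)<\tau$, the
assertion follows.
\end{proof}

\begin{rem}
For toric singularities, this kind of finiteness is parallel to
Hensley's bound \cite{He} on the volume of a lattice polytope with a
given positive number of interior lattice points.
\end{rem}

A first consequence is the gap conjecture for non-canonical
singularities. In dimension three it is a theorem of Jiang \cite{Ji},
from whom we take the reduction to a single divisor.

\begin{cor}
Assume \textup{(I)} or \textup{(G)}. Then for every $n$ there is
$\delta>0$ such that every $(1-\delta)$-lc variety of dimension $n$
is canonical.
\end{cor}

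\begin{proof}
Let $0<\delta<1/2$, and suppose that there are non-canonical
$(1-\delta)$-lc varieties of dimension $n$. Among the $\bQ$-factorial
ones, choose $X$ with the least number of divisors of log discrepancy
less than $1$.

Assume that there are two such divisors $E_1$, $E_2$. By
\cite[Corollary 1.4.3]{BCHM} there is a $\bQ$-factorial model
$Y_j\to X$ which extracts only $E_j$, and $-E_j$ is ample over $X$.
Then $K_{Y_j}$ is ample over $X$, and the log discrepancies of $Y_j$
are not less than those of $X$. By the choice of $X$, both $Y_j$ are
canonical. So both are the canonical model over $X$, which is
impossible.

Thus there is only one such divisor. Its center is $(1,1)$-sparse and
has mld in $[1-\delta,1)$. By Theorem~\ref{finite} with $\ep=1/2$,
this cannot happen for arbitrarily small $\delta$.
\end{proof}

The remaining two propositions compare (G) with other statements.

\begin{prop}\label{dense}
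Statement \textup{(G)} holds if and only if, for every $N$, the mld's
of $N$-dimensional terminal singularities form a nowhere dense subset
of $\bR$.
\end{prop}

\begin{proof}
If these mld's are dense in an interval, then some of them strictly
increase to a rational number $k/q$. The products of $q$ copies of
the corresponding singularities violate (G).

Conversely, let $(X,x)$ be terminal of dimension $N$ with
$\mld(x)=k-\delta$ and $0<\delta<1$. For an integer $D$ with
$0<D\delta<1/3$, put
\[
\varphi(t)=t+\fr{-t}+\psi(Dt).
\]
By \eqref{floor} and \eqref{psi} we have $\varphi(t)=k+1-D(k-t)$ for
$k-\delta\le t<k$, and $\varphi(t)>k+1$ for $t\ge k$. So $X[\varphi]$
is terminal with mld $k+1-D\delta$. If $\delta$ can be arbitrarily
small, then the mld's of terminal singularities of dimension $N+4$
are dense in $[k+\frac23,k+1]$.
\end{proof}

\begin{prop}
Assume that, for all $N$ and $a$, the $N$-dimensional klt
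singularities with mld equal to $a$ have bounded index. Fix $n$ and
$d$. Then no strictly increasing sequence of mld's of $n$-dimensional
klt pairs $(X,\D)$ with $d\D$ integral has a rational limit.
\end{prop}

\begin{proof}
Suppose that there is such a sequence. By Lemma~\ref{boundary} and
Lemma~\ref{resolution}~(ii), after passing to a subsequence we get
klt singularities $(X_i,x_i)$ of fixed dimension with
$\mld(x_i)=a-\delta_i$, where $a\in\bQ$, $\delta_i>0$ and
$\delta_i\to0$. For large $i$ there is an integer $M=M_i$ with
$Ma\in\bZ$ and $1<M\delta_i\le2$.

In \ref{setup} take $p=1$, and let $U$ be the surface singularity of
type $\frac1{2M}(1,1)$. Thus
$\mathsf N=\bZ^2+\bZ\cdot\frac1{2M}(1,1)$, and $\sigma$ is the
positive quadrant. With $\lambda=-\frac12(1,1)$ we get
\[
\varphi(t)=t+\frac{\fr{-Mt}}M=\frac{\down{Mt}+1}M .
\]
By Proposition~\ref{twist} the twisted product $Y_i$ has mld $a-1/M$.
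The singularity $U$ has mld $1/M$ and index $M$. So $Y_i\times U$ has
mld $a$ and index at least $M_i$. Since $M_i\to\infty$, this
contradicts the assumption.
\end{proof}

\section{Termination of flips}

By a \textsl{flip} of klt pairs we mean a diagram
$X\to Z\leftarrow X^+$ of small projective birational morphisms of
normal varieties, not both isomorphisms, such that $-(K_X+\D)$ and
$K_{X^+}+\D^+$ are ample over $Z$. Here $\D^+$ is the proper
transform of $\D$. We can now prove the main result.

\begin{thm}\label{main}
Suppose that there is an infinite sequence of flips
\[
(X_0,\D_0)\dashrightarrow(X_1,\D_1)\dashrightarrow(X_2,\D_2)
\dashrightarrow\cdots
\]
of projective klt pairs with rational boundaries. Then
\begin{enumerate}
\item[(i)]
there are terminal singularities of a fixed dimension, with a fixed
integer as mld, whose indices are unbounded;
\item[(ii)]
there are terminal singularities of a fixed dimension whose mld's
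strictly increase to an integer;
\item[(iii)]
in some dimension, the mld's of terminal singularities are dense in
an interval.
\end{enumerate}
In particular, each of \textup{(I)} and \textup{(G)} implies that no
such sequence exists.
\end{thm}

\begin{say}\label{moved}
Let $n=\dim X_0$, and write $a_i(E)=a(E,X_i,\D_i)$. For the flip
$X_i\to Z_i\leftarrow X_{i+1}$, consider the closed subset of $Z_i$
over which one of the two morphisms is not an isomorphism. Let
$F_i\subset X_i$ and $F_i^+\subset X_{i+1}$ be its preimages. We say
that $E$ is \textsl{moved} at step $i$ if its center on $X_i$ lies in
$F_i$, or equivalently, if its center on $X_{i+1}$ lies in $F_i^+$.
By \cite[Lemma 3.38]{KM} we have $a_{i+1}(E)>a_i(E)$ if $E$ is moved
at step $i$. Otherwise $a_{i+1}(E)=a_i(E)$. Put
\[
\mu_i=\min\{a_i(E)\mid E\text{ is moved at step }i\},\qquad
\alpha_i=\inf_{j\ge i}\mu_j .
\]
A divisor keeps its log discrepancy until it is moved. Hence
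$\alpha_i$ is the infimum of $a_i(E)$ over all $E$ which are moved at
some step $j\ge i$. The values of $a_i$ have a common denominator, so
this infimum is attained. Consequently $\alpha_i>0$, and
$\alpha_i=\mu_j$ for some $j\ge i$. By Theorem~\ref{landi} we have
$\mu_j\le n$. So the non-decreasing sequence $\alpha_i$ has a finite
limit $\alpha$.
\end{say}

The following lemma is the part of Shokurov's argument \cite{Sh}
which does not use the ACC.

\begin{lem}\label{strict}
We have $\alpha_i<\alpha$ for all $i$.
\end{lem}

\begin{proof}
Assume the contrary. After dropping finitely many flips, we have
$\mu_i\ge\alpha$ for all $i$, with equality for infinitely many $i$.
So there is $e\ge0$ such that, for infinitely many $i$, the set $F_i$
contains an $e$-dimensional subvariety $C_i$ whose generic point has
mld $\alpha$.

Let $V_i\subset X_i$ be the set of closed points with mld at most
$\alpha+e$. It is closed by Theorem~\ref{landi}, and it contains
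$C_i$ by Lemma~\ref{resolution}~(ii). Every point of $F_i^+$, closed
or not, has mld greater than $\alpha$. So the same lemma shows that
$V_{i+1}\cap F_i^+$ contains no subvariety of dimension $e$.

For an algebraic set $V$, let $h(V)$ be the dimension of the subspace
of the Borel--Moore homology $H_{2e}(V,\bQ)$ spanned by the
$e$-dimensional subvarieties. Restriction to an open subset is
surjective on these subspaces, and it is injective if the complement
has dimension less than $e$. Since
$V_{i+1}\setminus F_i^+\simeq V_i\setminus F_i$, we get
\[
h(V_{i+1})=h(V_i\setminus F_i)\le h(V_i).
\]
When $C_i$ exists, its class is non-zero on the projective set $V_i$
and vanishes on $V_i\setminus F_i$. So the inequality is strict for
infinitely many $i$, which is impossible.
\end{proof}

\begin{lem}\label{sparse}
There are $\tau$ and $m$ with the following property. For every $i$,
some $X_j$ has a $(\tau,m)$-sparse point with mld $\alpha_{i'}$,
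where $i'\ge i$.
\end{lem}

\begin{proof}
After dropping finitely many flips, we may assume that
$\alpha_0>\alpha-\frac12$. Let $r\ge2$ be an integer such that
$r(K_{X_0}+\D_0)$ is Cartier, and put $\tau=\up{r\alpha}/r$. Then
\[
\tau-\frac1r<\alpha\le\tau<\alpha_0+1 .
\]
Choose $i_1$ with $\alpha_{i_1}>\tau-1/r$.

Let $\mathcal E$ be the set of divisors $E$ with $a_0(E)<\tau$ which
are moved at some step. We claim that $\mathcal E$ is finite. If
$E\in\mathcal E$ is first moved at step $j$, then
\[
\mu_j\le a_j(E)=a_0(E)\le\tau-\frac1r<\alpha_{i_1},
\]
because $a_0(E)\in\frac1r\bZ$. Hence $j<i_1$. Moreover
$a_j(E)<\alpha_0+1\le\mu_j+1$. By Lemma~\ref{resolution}~(i), each
$j$ gives only finitely many such $E$. This proves the claim.

Now fix $i$. Take $j\ge i$ with $\mu_j=\alpha_i$, and let
$\xi\in F_j$ be the center of a divisor computing $\mu_j$. Then
$\mld(\xi)=\alpha_i$, which is less than $\tau$ by
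Lemma~\ref{strict}. Let $k\ord_E$ be a valuation with center $\xi$
and log discrepancy less than $\tau$. Then $E$ is moved at step $j$,
and $a_0(E)\le a_j(E)<\tau$. So $E\in\mathcal E$. Also
$k<\tau/\alpha_0$, since $a_j(E)\ge\alpha_0$. Therefore $\xi$ is
$(\tau,m)$-sparse with $m=\up{\tau/\alpha_0}\cdot\#\mathcal E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $d$ and $\ep>0$ such that $d\D_0$ is integral and $(X_0,\D_0)$
is $\ep$-lc. Then all pairs $(X_j,\D_j)$ have these two properties.
By Lemmas~\ref{strict} and \ref{sparse}, they have $(\tau,m)$-sparse
points whose mld's are less than $\alpha$ and arbitrarily close to
$\alpha$. These mld's take infinitely many values. By
Theorem~\ref{finite}, both (I) and (G) are false. This gives (i) and
(ii), and (iii) follows from Proposition~\ref{dense}.
\end{proof}

\begin{rem}
The dimensions in Theorem~\ref{main} depend on the sequence of flips,
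through $d$, $\ep$, $\tau$ and $m$, and not only on $n$. Thus the
argument needs (I) or (G) in all dimensions, even for flips of one
given dimension.
\end{rem}

\end{document}
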